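# Finiteness implies lacunarity: the n-or-infinity theorem for dynamically convex Reeb flows on spheres and lens spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abreu and Macarini proved that a non-degenerate lacunary contact form on a suitable prequantization of $B$ has exactly $\dim H_*(B;\mathbb Q)$ simple contractible closed orbits. For the standard sphere $S^{2n-1}$ and its finite quotients, we replace lacunarity by two of its consequences: dynamical convexity and finiteness of the number of simple orbits. Thus, in every dimension, a non-degenerate dynamically convex Reeb flow has exactly $n$ or infinitely many simple closed orbits. The best previous upper bound in the finite case was $2n-3$. We also remove non-degeneracy, counting only orbits detected by the fixed point index.

## 1. Introduction

A non-degenerate contact form is *lacunary* if the Conley–Zehnder indices of all its contractible closed Reeb orbits have the same parity. The main theorem of Abreu and Macarini [AM1] says that such a form, on a suitable prequantization of a closed symplectic manifold $B$, has exactly $r_B=\dim H_*(B;\mathbb Q)$ simple contractible closed orbits. They prove the corresponding statement for lens spaces. They present the theorem as a step towards the first of the following two questions, both posed in [AM1].

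* Does every contact form have either $r_B$ or infinitely many simple closed orbits?
* Is every contact form with finitely many simple closed orbits non-degenerate and lacunary?

We work on the standard contact sphere $S^{2n-1}$, $n\ge2$, so that $B=\mathbb CP^{n-1}$ and $r_B=n$, and on its quotients. A contact form is *dynamically convex* if $\mu_-(z)\ge n+1$ for every contractible closed orbit $z$. Here $\mu_-$ is the lower semicontinuous extension of the Conley–Zehnder index $\mu$. Convex hypersurfaces in $\mathbb R^{2n}$ with positive definite second fundamental form are dynamically convex [HWZ]. So are lacunary forms on the sphere [AM1, §1].

### Previous results

The lacunary case on the sphere goes back to Gürel [Gü]. The results of [AM1] were extended to a larger class of contact manifolds in [AM2]. See [Li, Xi] for further multiplicity results on prequantizations. For $n=2$, the alternative "two or infinitely many" is known [HWZ, CGHHL].

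For $n\ge3$, the best results without a parity assumption are due to Çineli, Ginzburg and Gürel. Suppose that the flow is dynamically convex and has finitely many simple closed orbits.

* There are at least $n$ simple orbits [CGG1, Theorem A].
* If the flow is non-degenerate and centrally symmetric, there are exactly $n$ [CGG1, Theorem B].
* If the flow is non-degenerate, there are at most $2n-3$. In particular there are exactly three on $S^5$ [CGG2, Theorem A and Corollary B].

The possible extra orbits are *alternating*: the parity of $\mu(\gamma^k)$ alternates with $k$. It is shown in [CGG2] that, for every $n>3$, the index constraints obtained in [CGG1] admit formal solutions with an alternating orbit.

### New results

**Theorem 1.** *Let $G$ be a finite group, possibly trivial, acting freely on the standard $S^{2n-1}$ by coorientation-preserving contactomorphisms. For a non-degenerate contact form $\alpha$ supporting the induced contact structure on $S^{2n-1}/G$, the following are equivalent.*

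1. *$\alpha$ is lacunary.*
2. *$\alpha$ is dynamically convex and has finitely many simple closed orbits.*
3. *$\alpha$ is dynamically convex and has exactly $n$ simple closed orbits.*

*In particular, a non-degenerate dynamically convex form has exactly $n$ or infinitely many simple closed orbits.*

This answers both questions for non-degenerate dynamically convex forms on spheres and lens spaces. It proves the contact Hofer–Zehnder conjecture of [Gü, CGG1] for this class, in all dimensions and without symmetry.

Call a simple closed orbit *essential* if some iterate of its Poincaré return map has non-zero fixed point index. A non-degenerate simple orbit is essential.

**Theorem 2.** *Let $\alpha$ be a dynamically convex, possibly degenerate, contact form on the standard $S^{2n-1}$ with finitely many simple closed orbits. Then exactly $n$ of them, $\gamma_1,\dots,\gamma_n$, are essential, and their periods are pairwise incommensurable. There are integers $l_i\ge1$ such that $\gamma_i^k$ has non-zero rational local symplectic homology if and only if $l_i\mid k$.*

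For example, a dynamically convex form with $n+1$ non-degenerate simple orbits has infinitely many simple orbits. Theorem 2 is a Reeb analogue of Shelukhin's theorem on Hamiltonian diffeomorphisms of complex projective space [Sh].

We make no claim about the other bases $B$ treated in [AM1]. We also do not exclude inessential degenerate orbits.

### The method

We group the closed orbits by commensurability of their periods. The key result, Proposition 8, is that the counting function of homologically visible orbits is superadditive *in each class separately*. In the non-degenerate case, each class contains only one simple orbit. An alternating orbit of period $b$ has one visible iterate of period at most $b$, and still only one of period at most $2b$. This contradicts superadditivity.

The model is an ellipsoid. In its torus-equivariant Floer cohomology, crossing a closed orbit multiplies the generator by a weight of the torus, and the product forces divisibility relations among these weights. A general flow has no torus symmetry. We construct a substitute by deforming the Floer differential with brackets against two classes whose actions are almost common multiples of all the periods.

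Maurer–Cartan deformations of symplectic cochains are familiar from the study of compactifications; see [BES]. The use of equivariant products to find non-zero powers for pseudo-rotations is inspired by the Hamiltonian case [CGG0].

## 2. Results used

From now on $\alpha$ is as in Theorem 2. We realize it on the boundary of a star-shaped domain $W\subset\mathbb R^{2n}$. Closed orbits need not be simple.

If $s>0$ is not a period, let $H_s$ be the Floer cohomology of a Hamiltonian of slope $s$. In terms of filtered symplectic homology, $H_s^j=SH^{<s}_{n-j}(W)$. For $s<s'$ there is an exact sequence
$$\cdots\to H_s^j\xrightarrow{\ \kappa\ }H_{s'}^j\to H^j_{s,s'}\to H_s^{j+1}\to\cdots,\tag{1}$$
where $\kappa$ is continuation and $H_{s,s'}$ is the cohomology in the action window $(s,s')$.

The product $H_s\otimes H_t\to H_{s+t}$ has degree $0$. The BV operator $\Delta$ and the bracket $\{\cdot,\cdot\}$ have degree $-1$. If $s$ is smaller than all periods, then $H_s=H^*(W)$ is generated by the unit, and multiplication by the unit is $\kappa$.

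### (F1) Chain-level operations

*For every $R>0$ there are cochain complexes $C_s$ over $\mathbb Z$, for $s>0$, strictly functorial maps $\kappa:C_s\to C_{s'}$ for $s\le s'$, and an operad action*
$$\mathcal O(k)\otimes C_{s_1}\otimes\dots\otimes C_{s_k}\to C_{s_1+\dots+s_k}$$
*commuting with $\kappa$ in each variable. Here $\mathcal O$ is a chain model of the framed little discs operad. Below level $R$, these complexes and the cones of $\kappa$ compute $H_s$ and $H_{s,s'}$, with their usual operations.*

This is the action-graded form of the theorem of Abouzaid, Groman and Varolgunes [AGV, Theorems 1.4 and 1.9, Proposition 1.11]. We apply it to $W\subset\mathbb R^{2n}$, using their extension to Liouville manifolds (Remark 1.5 and the appendix on geometrically bounded manifolds). Their construction works over $\mathbb Z$ in the exact case, and is $\mathbb Z$-graded here because $c_1=0$.

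Here is the translation. Their complex is the $T$-adic completion of a bar construction on Floer complexes over the Novikov ring. A solution is counted with the factor $T^E$, where $E$ is its topological energy. Choose the sign of the action $\mathcal A$ so that Reeb orbits have positive action. By exactness, $E$ is the sum of the input actions minus the output action. So all structure maps are homogeneous if $T^c\gamma$ is given weight $\mathcal A(\gamma)+c$.

Modulo $T^R$ the completion has no effect, and the complex is the direct sum of its weight spaces $C_s$. The map $\kappa$ is multiplication by $T^{s'-s}$. By their comparison with the telescope model, $C_s$ computes the direct limit of Floer cohomologies in the action window $(s-R,s]$. If $0<s<R$ is not a period, this is $H_s$.

Since the operations commute with $\kappa$, they are also defined when one input lies in a cone. Hence $x\in H_t$ gives maps
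$$x\,\cdot\,,\ \{x,\cdot\}:H_{s,s'}\to H_{s+t,s'+t}$$
that are compatible with (1) and satisfy the BV identities. In particular, if $x$ is even and $\Delta(x^a)=0$, then
$$\Delta(x^aw)=x^a\Delta w+a\,x^{a-1}\{x,w\},\qquad w\in H_{s,s'}.\tag{2}$$

### (F2) Local complexes

We use the following standard facts; see [CGG1, §2], [Gu] and [Zh, §6].

Each closed orbit $z$ has a local Floer complex, which is free of finite rank over $\mathbb Z$. It is an $S^1$-complex: it carries operators $\partial_0=d,\ \partial_1=\Delta,\ \partial_2,\dots$, with $\partial_j$ of degree $1-2j$ and $(\sum\partial_j)^2=0$. If $(s,s')$ contains a single period $\tau$, the $S^1$-complex of this window is equivalent to the direct sum of the local complexes of the orbits of period $\tau$.

The local complex of $z$ can be computed from a small non-degenerate perturbation of $\alpha$. It is then filtered, with one subquotient for each orbit $z'$ into which $z$ splits. This subquotient has generators $\check z'$ and $\hat z'$ of degrees $n-\mu(z')$ and $n-\mu(z')-1$. The orbit $z'$ is *bad* if it is an even iterate of an alternating orbit, and *good* otherwise.

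* If $z'$ is good and has covering multiplicity $m$, then $d=0$ and $\Delta\check z'=\pm m\hat z'$.
* If $z'$ is bad, then $d\hat z'=\pm2\check z'$ and $\Delta=0$.

Put $\epsilon(z')=(-1)^{\mu(z')+n+1}$, which is the fixed point index of $z'$. Let $\chi(z)$ be the sum of $\epsilon(z')$ over the good $z'$. This is $(-1)^{n+1}$ times the Euler characteristic of the rational local equivariant homology $CH_*(z)$. That homology is supported in degrees within $n-1$ of the mean index $\hat\mu(z)$.

The orbit $z$ is *$\mathbb F$-visible* if its local complex has non-zero cohomology over the field $\mathbb F$.

### (F3) The equivariant product

*Let $p$ be an odd prime, and suppose that $pt$ is not a period. Let $CF_t$ be a Floer complex of slope $t$. Over $\mathbb F_p$, the $p$-fold product has a degree-preserving equivariant refinement*
$$\mathcal P:H^*(\mathbb Z/p;\,CF_t^{\otimes p})\to H^*_{\mathbb Z/p}(CF_{pt}).$$
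*It becomes an isomorphism after inverting the degree two generator of $H^*(B\mathbb Z/p)$.*

This is the main theorem of Shelukhin and Zhao [SZ], extending Seidel [Se], applied to the time-one map of a Hamiltonian of slope $t$.

### (F4) The barcode

Let $\Sigma$ be the set of periods of $\mathbb Q$-visible orbits, and let $N(s)=\#(\Sigma\cap(0,s])$. Çineli, Ginzburg and Gürel proved the following for our $\alpha$.

* **(a)** $H_s$ is one-dimensional over every field. Over $\mathbb Q$ it lies in degree $-2N(s)$.
* **(b)** For each field $\mathbb F$, distinct $\mathbb F$-visible orbits have distinct periods.
* **(c)** If $z$ is $\mathbb Q$-visible of period $\tau$, then $CH_*(z)$ is one-dimensional and lies in degree $n-1+2N(\tau)$.
* **(d)** At least $n$ simple orbits have a $\mathbb Q$-visible iterate.

Parts (a)–(c) are [CGG1, Theorem C, Corollary D, Theorem E]. Part (d) is established in the proof of [CGG1, Theorem A], in §4.1, and is restated in the proof of [CGG2, Theorem D].

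By (a) and universal coefficients, the integral group $H_s$ is $\mathbb Ze_s$, with $|e_s|=-2N(s)$. In particular $\Delta=0$ on $H_s$. By (c), $\chi(z)=1$ if $z$ is $\mathbb Q$-visible. Otherwise $CH_*(z)=0$, so $\chi(z)=0$.

## 3. Crossing a period

The first lemma is known (compare [GGo]). We include the short proof.

**Lemma 3.** *Let $\gamma$ be a simple orbit with return map $\varphi$, and let $I$ denote the fixed point index. There are integers $a_j(\gamma)$, almost all zero, such that*
$$I(\varphi^k)=\sum_{j\mid k}j\,a_j(\gamma),\qquad \chi(\gamma^k)=\sum_{j\mid k}a_j(\gamma).$$
*Hence $\gamma$ is essential if and only if it has a $\mathbb Q$-visible iterate.*

*Proof.* Fix $k$ and a small non-degenerate perturbation. The orbit $\gamma^k$ splits into the orbits $(\gamma')^{k/j}$, where $j\mid k$ and $\gamma'$ is a simple orbit near $\gamma$ winding $j$ times along it.

Let $a_j$ be the sum of $\epsilon(\gamma')$ over those winding $j$ times, minus the sum of $\epsilon(\gamma')$ over the alternating ones winding $j/2$ times. A good iterate of $\gamma'$ has sign $\epsilon(\gamma')$, and a bad one has sign $-\epsilon(\gamma')$. This gives both formulas, for $k$ and all its divisors.

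By Möbius inversion, $ja_j$ is a signed sum of some of the numbers $I(\varphi^l)$ with $l\mid j$. So $a_j$ does not depend on the perturbation. The numbers $I(\varphi^l)$ are bounded [SS], and $j$ has $o(j)$ divisors. Hence $a_j=0$ for large $j$.

Finally, each of the sequences $I(\varphi^k)$ and $\chi(\gamma^k)$ vanishes identically if and only if all $a_j$ vanish. ∎

For a prime $p$, let $\mathbb Z_{(p)}$ be the localization of $\mathbb Z$ at $p$, with valuation $v_p$. For an $S^1$-complex $K$ of finite rank, let $HP(K)$ be the $\mathbb Z/2$-graded cohomology of $(K\otimes\mathbb Z_{(p)},\sum\partial_j)$. When it is finite, put
$$h_p(K)=\operatorname{length}HP^{\rm even}(K)-\operatorname{length}HP^{\rm odd}(K).$$
This is additive in short exact sequences. There is also a convergent spectral sequence from $H(K\otimes\mathbb Z_{(p)},d)$ to $HP(K)$, with first differential $\Delta$. Write $h_p(z)$ for the value of $h_p$ on the local complex of $z$.

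**Lemma 4.** *For every prime $p$, every simple orbit $\gamma$ and every $k\ge1$, the number $h_p(\gamma^k)$ is defined and*
$$h_p(\gamma^k)=\sum_{j\ge1,\ p^j\mid k}\chi(\gamma^{k/p^j}).$$

*Proof.* First take a non-degenerate orbit $(\gamma')^m$ of a perturbed form, with $\gamma'$ simple. We use (F2).

* If the orbit is good, both sides equal $\epsilon(\gamma')v_p(m)$.
* If it is bad and $p$ is odd, both sides vanish.
* If it is bad and $p=2$, the left side is $-\epsilon((\gamma')^m)=\epsilon(\gamma')$. On the right exactly one orbit is good, and it contributes $\epsilon(\gamma')$.

Now sum over the orbits into which $\gamma^k$ splits. Those with multiplicity divisible by $p^j$ occur only if $p^j\mid k$. They are exactly the $p^j$-th iterates of the orbits into which $\gamma^{k/p^j}$ splits. ∎

Divide the simple orbits into classes $1,\dots,r$ according to commensurability of their periods. Choose $\sigma_i>0$ so that all periods in class $i$ lie in $\sigma_i\mathbb N$.

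Call the numbers $m\sigma_i$, $m\ge1$, the *walls of class $i$*. Walls of different classes are distinct. A positive number is *regular* if it is not a wall. A *window for a wall $\tau$* is a pair of regular numbers $s<\tau<s'$ with no other wall between them. Put
$$N_i(s)=\#(\Sigma\cap\sigma_i\mathbb N\cap(0,s]).$$

By (F4), the indicator function of $\Sigma$ at $\tau$ is the sum of $\chi(z)$ over the orbits of period $\tau$. By Lemma 3, its value at $m\sigma_i$ is a finite linear combination of divisibility conditions on $m$. So there is an integer $D\ge1$ such that
$$\text{whether } m\sigma_i\in\Sigma\text{ depends only on } i\text{ and }\gcd(m,D).\tag{3}$$

**Lemma 5.** *Let $p\nmid D$ be prime, and use coefficients in $\mathbb Z_{(p)}$. Let $(s,s')$ be a window for $\tau=m\sigma_i$.*

1. *If $\tau\notin\Sigma$, then $\kappa:H_s\to H_{s'}$ is an isomorphism.*
2. *If $\tau\in\Sigma$, then $\kappa=0$. The module $H_{s,s'}$ is free on the image $\hat z_\tau$ of $e_{s'}$ and the homogeneous class $\check z_\tau$ mapping to $e_s$ in (1). Moreover,*
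$$\Delta\check z_\tau=\delta_\tau\hat z_\tau\quad\text{with}\quad v_p(\delta_\tau)=v_p(m).$$

*Proof.* By Lemma 4, the value of $h_p$ on the window is $\#\{j\ge1:\tau/p^j\in\Sigma\}$. By (3), this equals $v_p(m)$ if $\tau\in\Sigma$, and $0$ otherwise.

If $\tau\notin\Sigma$, the window is rationally acyclic, so $\kappa e_s=ce_{s'}$ with $c\neq0$. Then $H_{s,s'}=\mathbb Z_{(p)}/c$ lies in a single even degree. Thus $v_p(c)=h_p=0$.

If $\tau\in\Sigma$, then $\kappa=0$ by degree, and (1) gives the stated basis. The class $\hat z_\tau$ is even and $|\check z_\tau|=|\hat z_\tau|+1$. So $\Delta$ is the only possible differential in the spectral sequence. Since $HP$ is finite, $\delta_\tau\ne0$ and $h_p=v_p(\delta_\tau)$. ∎

## 4. Recurrent times

Throughout this section, $0<\eta<\min_i\sigma_i$. Call $t>0$ *$\eta$-recurrent with vector* $k\in\mathbb N^r$ if
$$0<t-k_iD\sigma_i<\eta\qquad\text{for all } i.$$
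When recurrent times are added, their vectors and their errors $\eta$ add. Call $s\ge0$ *$\eta$-safe* if $[s,s+\eta]$ contains no wall. Thus $0$ is $\eta$-safe.

Let $t$ be $\eta$-recurrent and let $s$ be $\eta$-safe. The walls of class $i$ in $(0,s+t]$ are those in $(0,k_iD\sigma_i]$, together with the translates by $k_iD\sigma_i$ of those in $(0,s]$. Using (3), we obtain two facts.

* The number $s+t$ is regular, and
$$N(s+t)=N(s)+\sum_i k_iN_i(D\sigma_i).\tag{4}$$
* If $s,s'$ are $\eta$-safe and form a window for $m\sigma_i$, then $(s+t,s'+t)$ is a window for $(m+Dk_i)\sigma_i$. One of these two walls lies in $\Sigma$ if and only if the other does.

**Lemma 6.** *For every sufficiently large prime $p$ there are $u,u'\in(\mathbb F_p^\times)^r$ with the following properties. The ratios $u_i/u_i'$ are pairwise distinct. For every $\eta$, each of $u$ and $u'$ is the reduction modulo $p$ of the vector of an $\eta$-recurrent time.*

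*Proof.* Put $w=(1/(D\sigma_i))_i\in\mathbb R^r$. Let $V$ be the smallest subspace defined over $\mathbb Q$ that contains $w$, and let $L=V\cap\mathbb Z^r$.

The coordinate functions are non-zero on $V$. They are pairwise non-proportional on $V$, since a constant of proportionality would be rational, whereas $w_i/w_j$ is irrational. Hence there are $l,l'\in L$ with
$$\prod_i l_il_i'\prod_{i<j}(l_il_j'-l_jl_i')\ne0.$$
Let $p$ be any prime not dividing this integer, and let $u,u'$ be the reductions of $l,l'$.

By Kronecker's theorem, every tail of the ray $\mathbb R_+w$ is dense in $V/pL$. So there are arbitrarily large $t_0$, and $k\in l+pL$, with $|t_0-k_iD\sigma_i|<\eta/2$ for all $i$. Take $t=t_0+\eta/2$. The same argument applies to $l'$. ∎

**Lemma 7.** *Let $p\nmid2D$ be prime, and use coefficients in $\mathbb Z_{(p)}$. Let $s$ be regular and let $J\in\mathbb N$. If $\eta$ is small enough and $t$ is $\eta$-recurrent, then $e_t^a\,e_s$ generates $H_{s+at}$ for $0\le a\le J$.*

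*Proof.* Choose regular numbers $s_0<\dots<s_l=s$ such that $s_0<\min_i\sigma_i$ and each consecutive pair is a window. Choose a power $q$ of $p$ with $q\ge J$ and $q>s/\min_i\sigma_i$. Take $\eta$ so small that $0$ and all the $s_j$ are $q\eta$-safe. Let $t$ be $\eta$-recurrent with vector $k$.

*Step 1: $e_t^q$ generates $H_{qt}$.* Let $t_1$ be one of $t,pt,\dots,(q/p)t$. By (4), $N(pt_1)=pN(t_1)$. Apply (F3) at slope $t_1$. Both the source and the target of $\mathcal P$ are free of rank one over $H^*(B\mathbb Z/p)$, with generators in the same degree $-2pN(t_1)$.

Since $\mathcal P$ becomes an isomorphism after localization, it is non-zero in that lowest degree. There, forgetting equivariance is an isomorphism on both sides and identifies $\mathcal P$ with the ordinary product. Thus $e_{t_1}^p\ne0$ modulo $p$. Iterating proves the claim.

*Step 2: $e_t^qe_{s_j}$ is a generator for every $j$.* Write
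$$e_t^qe_{s_j}=c_j\,e_{s_j+qt},$$
which is possible by (4). The class $e_{s_0}$ is the unit up to sign, and there is no wall between $qt$ and $s_0+qt$. So $c_0$ is a unit by Step 1.

Suppose that $c_{j-1}$ is a unit. Let $\tau=m\sigma_i$ be the wall in $(s_{j-1},s_j)$. The translated window contains the wall $\tau'=(m+qDk_i)\sigma_i$.

If $\tau\notin\Sigma$, both continuation maps are isomorphisms by Lemma 5. Hence $c_j$ is a unit.

If $\tau\in\Sigma$, compatibility with (1) gives
$$e_t^q\check z_\tau=c_{j-1}\check z_{\tau'},\qquad e_t^q\hat z_\tau=c_j\hat z_{\tau'}.$$
Applying (2) with $a=q$ yields
$$c_{j-1}\delta_{\tau'}\equiv c_j\delta_\tau\pmod q.$$
Since $m<q$, Lemma 5 gives $v_p(\delta_{\tau'})=v_p(\delta_\tau)=v_p(m)<v_p(q)$. Hence $c_j$ is a unit.

Finally, $e_t^qe_s=e_t^{q-a}(e_t^ae_s)$ is not divisible by $p$. So neither is $e_t^ae_s$. ∎

## 5. Superadditivity in each class

**Proposition 8.** *For every class $i$ and all $s_1,s_2>0$,*
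$$N_i(s_1)+N_i(s_2)\le N_i(s_1+s_2).$$

*Proof.* The functions $N_i$ are right-continuous step functions, so we may assume that $s_1$, $s_2$ and $s_3=s_1+s_2$ are regular.

**Step 1: choices.** Choose $s_0>0$ with $2s_0<\min(s_1,s_2,\sigma_1,\dots,\sigma_r)$. Choose a finite set $S\subset[s_0,s_3]$ of regular numbers that contains $s_0,2s_0,s_1,s_2,s_3$ and has at most one wall between consecutive elements.

Choose a prime $p\nmid 2D$ with $p>s_3/\min_i\sigma_i$, large enough for Lemma 6. Let $u,u'$ be given by that lemma. Put $J=\max(p,N(s_3))$. Take $\eta$ so small that all elements of $S\cup\{0\}$ are $2J\eta$-safe.

First choose an $\eta$-recurrent time $t'$ with vector $k'\equiv u'$ modulo $p$, such that the conclusion of Lemma 7 holds for all $s\in S$. Then choose an $\eta$-recurrent time $t$ with vector $k\equiv u$ modulo $p$, such that the conclusion of Lemma 7 holds for all the regular numbers $s+bt'$ with $s\in S$ and $0\le b\le J$.

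Put $x=e_t$ and $y=e_{t'}$. Over $\mathbb Z_{(p)}$,
$$x^ay^be_s\ \text{ generates }\ H_{s+at+bt'}\qquad(s\in S,\ 0\le a,b\le J).\tag{5}$$

**Step 2: brackets distinguish the classes.** Let $\tau=m\sigma_i\in\Sigma$ with $\tau<s_3$, and let $s<s'$ be the adjacent elements of $S$. By (5), the classes $x^a\check z_\tau$ and $x^a\hat z_\tau$ form a basis of $H_{s+at,s'+at}$ for $a\le J$. The same holds for $y$ and $t'$. By degree, there are $\lambda_\tau,\lambda'_\tau\in\mathbb Z_{(p)}$ with
$$\{x,\check z_\tau\}=\lambda_\tau\,x\hat z_\tau,\qquad\{y,\check z_\tau\}=\lambda'_\tau\,y\hat z_\tau.\tag{6}$$
Formula (2) becomes
$$\Delta(x^a\check z_\tau)=(\delta_\tau+a\lambda_\tau)\,x^a\hat z_\tau.$$

Since $m<p$, the number $\delta_\tau$ is a unit by Lemma 5. Choose $a\in\{1,\dots,p-1\}$ with $p\mid m+aDk_i$. Lemma 5, applied to the wall $(m+aDk_i)\sigma_i$, shows that $p\mid\delta_\tau+a\lambda_\tau$. Therefore
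$$\lambda_\tau\equiv-\delta_\tau/a\equiv\delta_\tau Du_i/m\pmod p.$$
In the same way, $\lambda'_\tau\equiv\delta_\tau Du_i'/m$. Thus $\lambda_\tau$ and $\lambda_\tau'$ are units, and
$$\lambda_\tau/\lambda'_\tau\equiv u_i/u_i'\pmod p.$$

Define non-zero linear forms in $\mathbb R[X,Y]$ by
$$\ell_\tau=\lambda_\tau X+\lambda'_\tau Y.$$
Since the ratios $u_i/u_i'$ are distinct,
$$\text{walls of different classes have non-proportional forms }\ell_\tau.\tag{7}$$

**Step 3: a strict model.** Apply (F1) with $R>s_3+J(t+t')$, and extend scalars to $\mathbb R$. The framed little discs operad is formal over $\mathbb R$ [GS, Še]. So $\mathcal O\otimes\mathbb R$ is connected to the BV operad by quasi-isomorphisms, which we may take to induce the standard identification on homology.

The system $(C_s,\kappa)$ is an algebra over a coloured operad. Its colours are the positive real numbers. Its complex of operations from $(c_1,\dots,c_k)$ to $c$ is $\mathcal O(k)$ if $\sum c_j\le c$, and zero otherwise. The formality quasi-isomorphisms induce quasi-isomorphisms of these coloured operads. In characteristic zero, such quasi-isomorphisms induce equivalences between the homotopy categories of algebras [Hi, §2].

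We may therefore replace $(C_s\otimes\mathbb R,\kappa)$ by a quasi-isomorphic system $(A_s,\kappa)$ in which the product and bracket commute with $\kappa$ and satisfy the differential graded Gerstenhaber identities strictly. The cohomology of the complexes and cones, and the operations on it, are unchanged.

**Step 4: deformation.** Represent $x,y$ by cocycles, denoted by the same letters. Let $\xi,\zeta$ be commuting variables of even degrees $2-|x|$ and $2-|y|$. Define
$$B_s=\bigoplus_{0\le a+b\le J}A_{s+at+bt'}\,\xi^a\zeta^b\quad(s>0),\qquad B_0=\bigoplus_{1\le a+b\le J}A_{at+bt'}\,\xi^a\zeta^b,$$
where $a,b\ge0$. Call $a+b$ the *order*. Extend $d$, $\kappa$, the product and the bracket linearly in $\xi,\zeta$, discarding terms of order greater than $J$. For $s\in S\cup\{0\}$, all the levels that occur are regular. Hence $H(B_s,d)$ is concentrated in even degrees.

There is an element $\beta\in B_0$ of degree $2$ with
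$$\beta=x\xi+y\zeta+(\text{order}\ge2),\qquad d\beta+\tfrac12\{\beta,\beta\}=0.$$
To construct it, start with $x\xi+y\zeta$. Suppose that $\Omega=d\beta+\frac12\{\beta,\beta\}$ vanishes in orders below $j$, where $j\ge2$. The Bianchi identity $d\Omega+\{\beta,\Omega\}=0$ shows that the order $j$ part of $\Omega$ is a $d$-cocycle. It has degree $3$, so it is exact. Subtracting a primitive from $\beta$ removes it. This process ends at order $J$.

The operator $d_\beta=d+\{\beta,\cdot\}$ squares to zero, commutes with $\kappa$, and is a derivation of the product. Put
$$\mathcal H_s=H(B_s,d_\beta).$$
These groups have continuation maps and compatible associative, graded commutative products.

For $s\in S\cup\{0\}$, the spectral sequence of the finite filtration by order starts from $H(B_s,d)$ and degenerates by parity. So there are classes $X,Y\in\mathcal H_0$ of degree $2$ with leading terms $x\xi$ and $y\zeta$. For $s\in S$ there is a class $E_s\in\mathcal H_s$ of degree $-2N(s)$ with leading term $e_s$.

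Multiplication by $X$ and $Y$ makes $\mathcal H_s$ a graded module over
$$\Lambda=\mathbb R[X,Y]/(X,Y)^{J+1}.$$
The class $X^aY^bE_s$ has leading term $x^ay^be_s\,\xi^a\zeta^b$. By (5), these leading terms, for $a+b\le J$, form a basis of $H(B_s,d)$. Therefore
$$\mathcal H_s\text{ is a free }\Lambda\text{-module with basis }E_s\qquad(s\in S).\tag{8}$$
Continuation maps are $\Lambda$-linear, and products are $\Lambda$-bilinear.

**Step 5: the deformed continuation maps.** Let $s<s'$ be consecutive elements of $S$. If $(s,s')\cap\Sigma=\emptyset$, then $\kappa E_s$ is a real multiple of $E_{s'}$ by degree. The multiple is non-zero because $\kappa e_s\ne0$.

If $(s,s')$ contains $\tau\in\Sigma$, we claim that
$$\kappa E_s=\ell_\tau E_{s'}.\tag{9}$$
By (8) and degree, $\kappa E_s$ is some linear form times $E_{s'}$. So it suffices to compute its leading term, of order one.

Represent $E_s$ by $v+v_1\xi+v_2\zeta+(\text{order}\ge2)$. Then
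$$dv=0,\qquad dv_1=-\{x,v\},\qquad dv_2=-\{y,v\}.$$
Since $\kappa e_s=0$, there is $w\in A_{s'}$ with $dw=-\kappa v$. Adding $d_\beta w$, we see that $\kappa E_s$ is represented by
$$(\kappa v_1+\{x,w\})\,\xi+(\kappa v_2+\{y,w\})\,\zeta+(\text{order}\ge2).\tag{10}$$

On the cone of $\kappa$, the differential and the bracket with $x$ are
$$d(f,g)=(-df,\ \kappa f+dg),\qquad\{x,(f,g)\}=(-\{x,f\},\ \{x,g\}).$$
The cocycle $(v,w)$ represents $\check z_\tau$, and
$$\{x,(v,w)\}+d(v_1,0)=(0,\ \kappa v_1+\{x,w\}).$$
Thus the class $[\kappa v_1+\{x,w\}]\in H_{s'+t}$ maps to $\{x,\check z_\tau\}\in H_{s+t,s'+t}$. This map is injective by Lemma 5, so (6) shows that the class equals $\lambda_\tau xe_{s'}$. Likewise $[\kappa v_2+\{y,w\}]=\lambda'_\tau ye_{s'}$. Substituting into (10) proves (9).

**Step 6: divisibility.** For $s\in S$ put
$$F_s=\prod_{\tau\in\Sigma,\ \tau<s}\ell_\tau\in\mathbb R[X,Y].$$
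Write $\doteq$ for equality up to a non-zero real factor. By Step 5, the image of $E_{s_0}$ in $\mathcal H_s$ is $\doteq F_sE_s$. Also $E_{s_0}^2\doteq E_{2s_0}$, since both have degree zero and the unit squares to the unit.

Continue this last identity to level $s_3=s_1+s_2$, by continuing the two factors on the left to levels $s_1$ and $s_2$. We obtain
$$F_{s_1}F_{s_2}\,E_{s_1}E_{s_2}\doteq F_{s_3}E_{s_3}.$$
By (8), $E_{s_1}E_{s_2}=P\,E_{s_3}$ for some homogeneous $P\in\Lambda$. Hence $F_{s_1}F_{s_2}P\doteq F_{s_3}$ in $\Lambda$. This identity is homogeneous of polynomial degree $N(s_3)\le J$, so it holds in $\mathbb R[X,Y]$.

Thus $F_{s_1}F_{s_2}$ divides the non-zero polynomial $F_{s_3}$. By unique factorization and (7), we may compare the numbers of linear factors coming from walls of class $i$. This gives $N_i(s_1)+N_i(s_2)\le N_i(s_3)$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 2

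*The visible periods in a class form an arithmetic progression.* Fix a class $i$ that has a wall in $\Sigma$. Put $f(m)=N_i(m\sigma_i)$ and $\rho=f(D)/D$. Proposition 8 and (3) give
$$Df(m)\le f(Dm)=mf(D),$$
so $f(m)\le\rho m$ for all $m\ge0$.

Let $m_0$ be the least positive integer with $m_0\sigma_i\in\Sigma$. Then $m_0\le D$ and $1=f(m_0)\le\rho m_0$. Since $\gcd(D-m,D)=\gcd(m,D)$, no $m$ with $D-m_0<m<D$ has $m\sigma_i\in\Sigma$. Therefore
$$\rho D-1=f(D)-1\le f(D-m_0)\le\rho(D-m_0).$$
Thus $\rho=1/m_0$, and in particular $m_0\mid D$. Superadditivity now gives $\lfloor m/m_0\rfloor\le f(m)\le m/m_0$. Hence
$$\Sigma\cap\sigma_i\mathbb N=b_i\mathbb N,\qquad b_i=m_0\sigma_i.$$

*One orbit carries the whole progression.* Let $z$ be $\mathbb Q$-visible with period in $b_i\mathbb N$, and let $p$ be any prime. All values of $\chi$ on orbits of $\alpha$ are non-negative, so Lemma 4 gives $h_p(z^p)\ge\chi(z)=1$. The local complex of $z^p$ is therefore not acyclic over $\mathbb Z_{(p)}$. By Nakayama's lemma, $z^p$ is $\mathbb F_p$-visible.

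The period of $z^p$ lies in $b_i\mathbb N\subset\Sigma$, so some $\mathbb Q$-visible orbit has this period. That orbit is also $\mathbb F_p$-visible, by universal coefficients. By (F4)(b) it equals $z^p$.

By induction on the number of prime factors, all iterates of the $\mathbb Q$-visible orbit $z_i$ of period $b_i$ are $\mathbb Q$-visible. By (F4)(b), they are all the $\mathbb Q$-visible orbits of the class. Write $z_i=\gamma_i^{l_i}$ with $\gamma_i$ simple. By Lemma 3, $\gamma_i$ is the only essential simple orbit of its class, and a class with no wall in $\Sigma$ contains no essential orbit.

After renumbering, we have
$$\Sigma=b_1\mathbb N\sqcup\dots\sqcup b_\nu\mathbb N,$$
where $\nu$ is the number of essential simple orbits.

*The count.* By (F4)(d), $\nu\ge n$. By (F4)(c), the $\mathbb Q$-visible orbit of period $\tau\in\Sigma$ has equivariant homology in degree
$$n-1+2\sum_{j=1}^\nu\lfloor\tau/b_j\rfloor.$$
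This degree is within $n-1$ of the mean index. Apply this to all iterates of the orbit and use homogeneity: its mean index equals $2\sum_j\tau/b_j$. The lower bound on the degree then reads
$$\sum_{j=1}^\nu\big(\tau/b_j-\lfloor\tau/b_j\rfloor\big)\le n-1\qquad(\tau\in\Sigma).\tag{11}$$

Take an $\eta$-recurrent time $t$ with vector $k$. The $\nu$ numbers $k_jD\sigma_j\in b_j\mathbb N$ are distinct and lie in $(t-\eta,t)$. Let $\tau$ be the smallest of them. For each of the other $\nu-1$ indices $j$, the $j$-th term of (11) exceeds $1-\eta/b_j$. Letting $\eta\to0$ gives $\nu-1\le n-1$. Hence $\nu=n$. ∎

### Proof of Theorem 1

Let $\tilde\alpha$ be the lift of $\alpha$ to the sphere. Its closed orbits are the lifts of the contractible closed orbits of $\alpha$, with the same indices. So lacunarity, dynamical convexity and finiteness of the number of simple orbits each hold for $\alpha$ if and only if they hold for $\tilde\alpha$.

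The implication 1 ⇒ 2 follows from [AM1] applied to $\tilde\alpha$. The implication 3 ⇒ 2 is trivial.

Assume condition 2. Every simple orbit of $\tilde\alpha$ is non-degenerate, hence essential and $\mathbb Q$-visible. By Theorem 2, there are exactly $n$ of them and all $l_i$ equal $1$. So every closed orbit is $\mathbb Q$-visible, and by (F4)(c) its index is congruent to $n+1$ modulo $2$. This proves condition 1.

The $n$ simple orbits of $\tilde\alpha$ have distinct periods, so $G$ preserves each of them. The simple orbits of $\alpha$ correspond to the $G$-orbits in the set of simple orbits of $\tilde\alpha$. Hence $\alpha$ has exactly $n$ simple closed orbits, which proves condition 3. ∎
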